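\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\setlist[enumerate,1]{label=(\roman*),leftmargin=*}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Eoo}{\mathbb{E}_\infty}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\DAlg}{\mathrm{DAlg}}
\newcommand{\Fam}{\mathrm{Fam}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\can}{\mathrm{can}}
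\newcommand{\ev}{\mathrm{ev}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title{Strict commutativity of bounded ring spectra and finite dimensional semirings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral homology of an $\Eoo$-ring $R$ with cells in a bounded range of dimensions is strictly commutative. More precisely, $\Z\otimes R$ is functorially a derived commutative ring, and the Tate-valued Frobenius of $R$ makes each of its $p$-completions a derived $\delta$-ring. This applies to all finite $\Eoo$-rings and to all connective $\Eoo$-rings of finite Tor-amplitude over the sphere. In particular, spectral schemes of finite Tor-amplitude over the sphere become derived schemes after base change to $\Z$.

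The proof resolves $R$ by K-theory spectra of free symmetric monoidal groupoids, which the Segal conjecture makes projective relative to bounded spectra. The Sullivan conjecture gives an unstable companion: an $\Eoo$-semiring with finite dimensional components is a simplicial commutative semiring in a unique way. From this we obtain a characterization of the $\Eoo$-rings which admit a strictly commutative model.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\tableofcontents

\section{Introduction}

There are two ways to do commutative algebra up to homotopy. One can ask that the ring axioms hold up to coherent homotopy. This leads to $\Eoo$-rings, which are what a multiplicative infinite loop space machine produces \cite{May,GGN}. Or one can resolve by ordinary commutative rings. This leads to simplicial commutative rings, also called \emph{animated rings}, and to their nonconnective extension, the \emph{derived rings} of Bhatt and Mathew \cite{Rak}. Every derived ring has an underlying $\Eoo$-algebra over $\Z$, and rationally the two notions agree. Integrally, a derived ring has much more structure: a Frobenius endomorphism modulo each prime, exterior powers of its modules, and a derived de Rham complex. Most $\Eoo$-algebras over $\Z$ admit no such structure. For instance $\Z\otimes\mathrm{MU}$ does not, because its homotopy ring has no divided powers. Obstructions to strict commutativity also persist in models such as $\Gamma$-spaces \cite{Law}.

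There are two familiar classes of $\Eoo$-rings $R$ for which $\Z\otimes R$ is a derived ring for evident reasons. If $R$ is flat over the sphere, then $\Z\otimes R$ is an ordinary ring. Its $p$-completions carry lifts of Frobenius, a fact which is central to the work of Carmeli, Nikolaus and Yuan on spherical group rings \cite{CNY}. If $R=\bS^X$ is the dual of a finite complex, then $\Z\otimes R$ is the totalization of the cosimplicial ring of cochains on $X$. This structure underlies the integral models for spaces of Horel \cite{Hor} and Antieau \cite{Ant}. For an arbitrary finite $\Eoo$-ring, the Segal conjecture turns the Tate-valued Frobenius of Nikolaus and Scholze \cite{NS} into an endomorphism of the $p$-completion, whose coherence has been studied by Yuan \cite{Yuan}.

In both of these classes, strict commutativity comes from a special feature of the ring. We show that it is in fact forced by a condition on the underlying spectrum. Call a spectrum \emph{bounded} if it is bounded below and its integral homology vanishes in large degrees. Finite spectra are bounded, and so are connective spectra of finite Tor-amplitude. Our main result is the following.

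\begin{thmintro}[Theorems \ref{thm:main} and \ref{thm:frob}]
Let $R$ be an $\Eoo$-ring whose underlying spectrum is bounded. Then the $\Eoo$-algebra $\Z\otimes R$ underlies a derived ring, functorially in $R$. For every prime $p$, the Tate-valued Frobenius of $R$ induces an endomorphism of the derived ring $(\Z\otimes R)^\wedge_p$ which lifts the Frobenius of $\Fp\otimes R$, so that $(\Z\otimes R)^\wedge_p$ is functorially a derived $\delta$-ring. The same holds for graded $\Eoo$-rings each of whose homogeneous pieces is bounded.
\end{thmintro}

\noindent
Here is what this says in three cases.
\begin{enumerate}
\item If $R$ is flat, we recover the Frobenius lifts on the $p$-completions of $\pi_0R$.
\item If $R=\bS^X$, we recover the usual derived ring of cochains. Functoriality then says that \emph{every} $\Eoo$-map $\bS^Y\to\bS^X$ induces a map of derived rings, whether or not it comes from a map of spaces.
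\item If $R$ is connective, then $\Z\otimes R$ is an animated ring. Thus $H_*(R;\Z)$ has divided powers, and $\pi_0(R^\wedge_p)$ is a $\delta$-ring without any flatness assumption. Globally, a spectral scheme of finite Tor-amplitude over the sphere has an underlying derived scheme (Section \ref{sec:app}).
\end{enumerate}
The sphere is essential as a base: an $\Eoo$-algebra over $\Z$ whose underlying module is perfect need not be a derived ring (Remark \ref{rmk:sharp}).

The idea of the proof is easiest to see when $R$ is connective. One would like to resolve $R$ by rings whose underlying spectra are sums of copies of $\bS$, and then apply $\pi_0$. Free $\Eoo$-rings are not of this form, since they involve the spaces $B\Sigma_n$. So we allow all sums of the spectra $\Sigma^\infty_+BG$, for finite groups $G$. These are the spectra which the machine of \cite{GGN} assigns to free symmetric monoidal groupoids on groupoids with finite automorphism groups. They are closed under the formation of free $\Eoo$-rings. Moreover, by Carlsson's theorem \cite{Car}, they behave like projective objects when mapped to connective bounded spectra. We define
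\[
\Theta(R)=\colim_{P\to R}\pi_0P,
\]
where $P$ runs over the $\Eoo$-rings with such an underlying spectrum and the colimit is formed in animated rings. Closure under free algebras lets us forget the multiplication when computing this colimit. Projectivity then identifies it with the cellular chain complex of $R$. For nonconnective $R$ we use cosimplicial $P$. Resolving by an additive category of test spectra is the mechanism of synthetic spectra \cite{Pst}, and the idea of drawing extra multiplicative structure out of the Segal conjecture goes back to \cite{NS,Yuan}.

A second theme is that the same phenomenon occurs before group completion. There the Sullivan conjecture replaces the Segal conjecture, and no base change to $\Z$ is needed.

\begin{thmintro}[Theorem \ref{thm:null} and Corollary \ref{cor:char}]
An $\Eoo$-monoid or $\Eoo$-semiring in spaces whose components are finite dimensional is strictly commutative in a unique way. A connective $\Eoo$-ring $A$ underlies an animated ring if and only if $\Z\times A$ is the ring completion of an $\Eoo$-semiring with finite dimensional components.
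\end{thmintro}

\noindent
For connected finite complexes, Hubbuck's torus theorem \cite{Hub} gives much more. The interest here lies in monoids such as $\coprod_n\mathbb{CP}^n$, whose components have growing dimension.

Two questions are left open. We do not prove that $\Theta$ is the only functorial lift of $R\mapsto\Z\otimes R$, and we do not determine which derived $\delta$-rings arise from bounded $\Eoo$-rings.

\medskip\noindent
\textbf{Organization of the paper.}
Section \ref{sec:null} treats monoids and semirings. In Section \ref{sec:bounded} we resolve connective bounded spectra by groupoids, and in Section \ref{sec:cosimp} we remove the connectivity assumption. Section \ref{sec:graded} makes these resolutions multiplicative. The derived ring structure is constructed in Section \ref{sec:main} and the Frobenius lift in Section \ref{sec:frob}. Section \ref{sec:app} contains consequences and shows that the hypotheses are needed.

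\medskip\noindent
\textbf{Conventions.}
We work with $\infty$-categories as in \cite{HTT,HA}. We write $\cS$ for spaces, $\Sp$ for spectra, $\otimes$ for the smash product and $\hom$ for mapping spectra, and we regard abelian groups as spectra. A spectrum is \emph{free} if it is a sum $\bS^{(I)}$ of copies of $\bS$. A functor is \emph{additive} if it preserves finite sums. Colimits over large categories are formed in a larger universe; those which appear in the main results turn out to be small objects.

We use two properties of the $\infty$-category $\DAlg$ of derived rings \cite[Sections 4.2 and 4.3]{Rak}. Its connective objects are the animated rings, and its discrete objects are the ordinary commutative rings. The forgetful functor $\DAlg\to\CAlg_\Z$ is conservative and preserves limits and colimits. In particular, limits and sifted colimits of derived rings are computed on underlying spectra.

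\section{Finite dimensional monoids and semirings}\label{sec:null}

An $\Eoo$-semiring is a commutative algebra for the tensor product of $\Eoo$-monoids constructed in \cite[Theorem 5.1]{GGN}. Both $\Eoo$-monoids and $\Eoo$-semirings are the models in $\cS$ of an algebraic theory \cite[Appendix B]{GGN}. An \emph{animated} commutative monoid or semiring is a model in $\cS$ of the corresponding ordinary theory. These are presented by simplicial commutative monoids and semirings \cite[Section 5.5.9]{HTT}.

\begin{defn}
A groupoid is \emph{finitary} if it is small and all its automorphism groups are finite. A space $X$ is \emph{null} if $X\to\Map(BG,X)$ is an equivalence for every finite group $G$.
\end{defn}

Miller's theorem \cite{Mil} states that every finite dimensional CW complex is null. Hence so is every space whose components are equivalent to finite dimensional complexes.

\begin{thm}\label{thm:null}
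The forgetful functors from animated commutative monoids to $\Eoo$-monoids, and from animated commutative semirings to $\Eoo$-semirings, restrict to equivalences between the full subcategories of objects whose underlying spaces are null.
\end{thm}

\begin{proof}
We treat semirings; the case of monoids is the same. Put $\Fr(X)=\coprod_n(X^n)_{h\Sigma_n}$. The free $\Eoo$-monoid functor is symmetric monoidal and preserves colimits, so the free $\Eoo$-semiring on $X$ has underlying space $T(X)=\Fr(\Fr(X))$. For a finite set $X$ this is a finitary groupoid, and its set of components is the polynomial semiring on $X$. Thus the ordinary theory of commutative semirings is the homotopy category of the theory of $\Eoo$-semirings, and the forgetful functor is restriction along the projection. Let $T\to T'$ be the resulting map of monads on $\cS$.

Let $L$ be the localization of $\cS$ onto null spaces. It preserves finite products, because $\Map(Y,X)$ is null whenever $X$ is. For a finite set $X$, the map $T(X)\to T'(X)=\pi_0T(X)$ is an $L$-equivalence. Both monads preserve sifted colimits, so $T(X)\to T'(X)$ is an $L$-equivalence for every space $X$.

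For either theory, composition with $L$ is left adjoint to the inclusion of null models into all models. So the forgetful functor from null models to null spaces has a left adjoint, and the associated monads are $LT$ and $LT'$. These forgetful functors are conservative and create the realizations of simplicial objects which are split in null spaces. They are therefore monadic. Since $LT\to LT'$ is an equivalence, the result follows from \cite[Corollary 4.7.3.16]{HA}.
\end{proof}

\begin{cor}\label{cor:char}
The ring completion of an $\Eoo$-semiring with finite dimensional components underlies an animated ring. A connective $\Eoo$-ring $A$ underlies an animated ring if and only if $\Z\times A$ is the ring completion of such a semiring.
\end{cor}

\begin{proof}
For an animated semiring $M$, let $M^+$ be the universal animated ring under $M$. There is a natural map of $\Eoo$-rings $M^{\mathrm{gp}}\to M^+$ from the ring completion of \cite[Theorem 7.5]{GGN}. It is an equivalence for $M=\N[x_1,\dots,x_n]$, and both sides preserve sifted colimits, so it is always an equivalence. With Theorem \ref{thm:null} this gives the first assertion. If $\Z\times A$ underlies an animated ring, then so does its localization $A$ at the idempotent $(0,1)$.

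Conversely, let $A$ be a simplicial commutative ring. Put $F_0=\{0\}$, and for $n\ge1$ let $F_n$ be the $(n-1)$-skeleton of the simplicial set $A$. For $m,n\ge1$ the product $F_m\times F_n$ has dimension at most $m+n-2$, which is at most both $m+n-1$ and $mn-1$. Hence
\[
M=\coprod_{n\ge0}\{n\}\times F_n\subseteq\N\times A
\]
is a simplicial subsemiring, and its components are finite dimensional. The telescope of translation by $(1,0)$ on $M$ is $\Z\times A$. Thus $H_*(\Z\times A)$ is obtained from the additive Pontryagin ring $H_*(M)$ by inverting $(1,0)$, and this inverts all of $\pi_0M$. By the group completion theorem \cite{MS}, the map $M^{\mathrm{gp}}\to\Z\times A$ is a homology equivalence of grouplike H-spaces, and so it is an equivalence.
\end{proof}

\section{Bounded spectra and finitary groupoids}\label{sec:bounded}

We now pass to spectra. The spaces $BG$ do map nontrivially to the sphere spectrum, so the argument of Section \ref{sec:null} is no longer available. What remains true is that these mapping spectra are connective.

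\begin{defn}
A spectrum $X$ is \emph{bounded} if it is bounded below and $H_k(X;\Z)=0$ for $k\gg0$. We write $\cW\subseteq\Sp$ for the full subcategory of retracts of the spectra $\Sigma^\infty_+\mathcal G$, where $\mathcal G$ is a finitary groupoid.
\end{defn}

The upper bound refers to homology, so $\bS$ is bounded and the Eilenberg--MacLane spectrum $\Z$ is not. Bounded spectra are closed under finite limits, shifts and smash products.

Finitary groupoids are closed under disjoint unions, finite products and the operations $\mathcal G\mapsto(\mathcal G^n)_{h\Sigma_n}$. Hence $\cW$ contains the free spectra and is closed under sums, retracts, smash products and the extended powers $\Sym^n(W)=(W^{\otimes n})_{h\Sigma_n}$. Each $W\in\cW$ is connective, and $\pi_0W$ is a free abelian group.

Say that a connective spectrum $X$ has \emph{dimension at most $d$} if $H_d(X;\Z)$ is free and $H_k(X;\Z)=0$ for $k>d$. Every connective bounded spectrum has finite dimension.

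\begin{lem}\label{lem:dim}
A spectrum of dimension at most $0$ is free. If $X$ has dimension at most $d$, with $d\ge1$, there is a cofiber sequence $X'\to\bS^{(I)}\to X$ in which $X'$ has dimension at most $d-1$.
\end{lem}

\begin{proof}
The first claim follows from the theorems of Hurewicz and Whitehead. For the second, choose a map $\bS^{(I)}\to X$ which is surjective on $\pi_0$. Its fiber $X'$ is connective, and $H_kX'\cong H_{k+1}X$ for $k\ge1$. If $d=1$, then $H_0X'$ is an extension of a subgroup of $\Z^{(I)}$ by the free group $H_1X$, and so it is free.
\end{proof}

The input from the Segal conjecture is Carlsson's theorem \cite{Car} that the stable cohomotopy groups $\pi^k(BG)$ of a finite group $G$ vanish for all $k>0$.

\begin{prop}\label{prop:segal}
If $W\in\cW$ and $X$ is connective and bounded, then $\hom(W,X)$ is connective.
\end{prop}

\begin{proof}
Connective spectra are closed under cofibers, products and retracts. By Lemma \ref{lem:dim} we may therefore assume that $X=\bS^{(I)}$ and $W=\Sigma^\infty_+BG$. Write $BG$ as the union of finite skeleta $B_n$, and consider the Milnor sequences
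\[
0\to{\lim_n}^1\,\pi^{k-1}(B_n)\to\pi^k(BG)\to\lim_n\pi^k(B_n)\to0.
\]
By Carlsson's theorem, the tower $\{\pi^k(B_n)\}_n$ has vanishing $\lim^1$ for $k\ge0$ and vanishing limit for $k\ge1$. A tower of countable groups with vanishing $\lim^1$ is Mittag-Leffler \cite{Gray}, and a Mittag-Leffler tower with vanishing limit is pro-zero. So our tower is Mittag-Leffler for $k=0$ and pro-zero for $k\ge1$. Both properties pass to the towers $X^k(B_n)=\bigoplus_I\pi^k(B_n)$. The Milnor sequence for $X$ now gives $X^k(BG)=0$ for $k\ge1$.
\end{proof}

\begin{defn}
An \emph{approximation} consists of an additive functor $F\colon\cW\to\Sp$, an exact functor $G\colon\Sp\to\Sp$, and a natural transformation $F\to G|_\cW$ which is an equivalence on free spectra.
\end{defn}

The case $G=0$ is allowed. It amounts to an additive functor which vanishes on free spectra.

\begin{prop}\label{prop:conn}
For every approximation $F\to G|_\cW$ and every connective bounded spectrum $X$, the natural map
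\[
\colim_{W\in\cW,\ W\to X}F(W)\longrightarrow G(X)
\]
is an equivalence.
\end{prop}

\begin{proof}
Write $\Lambda(X)$ for the source. Since $\cW$ is additive, $\Omega^\infty$ induces an equivalence
\[
\Fun^\Pi(\cW^\op,\Sp_{\ge0})\simeq\Fun^\Pi(\cW^\op,\cS)
\]
between $\infty$-categories of functors which preserve finite products \cite[Corollary 2.10]{GGN}. Colimits on the left are computed objectwise. Let $\widetilde F$ be the left Kan extension of $F$ along the Yoneda embedding into this category. It preserves all colimits, because $F$ is additive \cite[Proposition 5.5.8.15]{HTT}. The pointwise formula for Kan extensions gives $\Lambda(X)\simeq\widetilde F(\nu X)$, where $\nu X=\tau_{\ge0}\hom(-,X)$.

By Proposition \ref{prop:segal}, $\nu$ takes a cofiber sequence of connective bounded spectra to a cofiber sequence. Hence so does $\Lambda$. If $X$ is free, then it lies in $\cW$ and $\Lambda(X)\simeq F(X)\simeq G(X)$. The general case follows by induction on the dimension, using Lemma \ref{lem:dim}.
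\end{proof}

\section{Cosimplicial resolutions}\label{sec:cosimp}

Cells of negative dimension will be reached by totalizations. We first recall some consequences of the Dold--Kan correspondence; see \cite[Sections 1.2.3 and 1.2.4]{HA} for the dual statements.

For a cosimplicial spectrum $V$, let $N^qV$ be the fiber of its $q$th matching map. In the homotopy category of spectra this is the $q$th term of the normalized complex. It is the retract of $V^q$ cut out by a universal integral combination of cosimplicial operators, and each $V^m$ is a finite sum of copies of the $N^qV$ with $q\le m$. We say that $V$ has \emph{length at most $n$} if $N^qV=0$ for $q>n$. Equivalently, $V$ is right Kan extended from $\Delta_{\le n}$. In that case $\Tot V=\lim_{\Delta_{\le n}}V$, and this limit can be computed over a finite poset.

\begin{defn}
Let $\cD$ be the $\infty$-category of cosimplicial spectra of finite length. Let $\cV\subseteq\cD$ consist of the objects whose terms lie in $\cW$, and let $\cV_n\subseteq\cV$ consist of those of length at most $n$.
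\end{defn}

\begin{lem}\label{lem:length}
\leavevmode
\begin{enumerate}
\item Having length at most $n$ is preserved by colimits and by the levelwise application of additive functors. On objects of length at most $n$, totalization commutes with colimits and with exact functors.
\item The category $\cD$ is closed under levelwise smash products, and $\Tot\colon\cD\to\Sp$ is symmetric monoidal.
\item The category $\cV$ is closed under smash products and extended powers, and restriction is an equivalence $\cV_n\simeq\Fun(\Delta_{\le n},\cW)$.
\end{enumerate}
\end{lem}

\begin{proof}
The functors $N^q$ commute with colimits and with additive functors, and finite limits of spectra commute with colimits and with exact functors. This gives (i).

The spectrum $N^m(V\otimes V')$ is the sum of the $N^qV\otimes N^{q'}V'$ over the jointly injective pairs of surjections $[m]\to[q]$ and $[m]\to[q']$. Such pairs exist only if $m\le q+q'$, so lengths are subadditive. The functor $\Tot$ is lax symmetric monoidal, being right adjoint to the constant functor, and it preserves the unit. Since $\Delta^\op$ is sifted, (i) gives
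\[
\Tot(V\otimes V')\simeq\lim_{[a]\in\Delta}\lim_{[b]\in\Delta}V^a\otimes V'^b\simeq\Tot V\otimes\Tot V'.
\]
This proves (ii).

The first part of (iii) follows from (i), (ii) and the closure properties of $\cW$. If $V$ has length at most $n$ and $V^0,\dots,V^n$ lie in $\cW$, then so do all $N^qV$, and hence all $V^m$. This proves the second part.
\end{proof}

Fix $n$, and identify $\cV_n$ with $\Fun(\Delta_{\le n},\cW)$. For $q\le n$, the evaluation $\ev_q\colon\cV_n\to\cW$ has the left adjoint
\[
l_q(W)=W\otimes\Sigma^\infty_+\Delta([q],-).
\]
Collapsing the subfunctor of noninjective maps in $\Delta([n],-)$ gives a quotient $\pi\colon l_n(W)\to j(W)$. The object $j(W)$ is zero in degrees less than $n$ and is $W$ in degree $n$. Hence $\Tot j(W)\simeq\Sigma^{-n}W$.

\begin{lem}\label{lem:disk}
We have $\Tot l_q(W)\simeq0$ for $q<n$, and $\Tot\pi\colon\Tot l_n(W)\to\Tot j(W)$ is an equivalence.
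\end{lem}

\begin{proof}
We may assume $W=\bS$. The spectra involved are then finite, so it suffices to compute homology. The homology of $\Tot l_q(\bS)$ is computed by the normalized cochain complex of $\Z[\Delta([q],-)]$, with the terms of degree greater than $n$ discarded.

Normalize by dividing out the images of the cofaces $d^i$ with $i>0$. In degree $m$, a basis is then given by the maps $[q]\to[m]$ whose image contains $\{1,\dots,m\}$, and the differential is induced by $d^0$. It takes the surjections onto $[m]$ bijectively to the nonsurjective basis elements of degree $m+1$, and it annihilates the nonsurjective basis elements. So the full complex is acyclic and lies in degrees at most $q+1$. For $q<n$ nothing is discarded. For $q=n$ the remaining cohomology is a single copy of $\Z$, generated by the identity of $[n]$, which $\pi$ takes to a generator.
\end{proof}

For an approximation $F\to G|_\cW$ and $V\in\cV$, there is a natural map $\Tot F(V)\to\Tot G(V)\simeq G(\Tot V)$.

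\begin{prop}\label{prop:key}
For every approximation $F\to G|_\cW$ and every bounded spectrum $X$, the natural map
\[
\colim_{V\in\cV,\ \Tot V\to X}\Tot F(V)\longrightarrow G(X)
\]
is an equivalence.
\end{prop}

\begin{proof}
Since $\cV$ is the increasing union of the $\cV_n$, it suffices to prove the statement with $\cV_n$ in place of $\cV$, for each $n$ such that $\Sigma^nX$ is connective. For a functor $H\colon\cV_n\to\Sp$, consider the comparison map
\[
c_H\colon\colim_{W\in\cW,\ \Tot j(W)\to X}H(jW)\longrightarrow\colim_{V\in\cV_n,\ \Tot V\to X}H(V).
\]

We claim that $c_H$ is an equivalence for $H=F\circ\ev_q$ with $q\le n$. Since $l_q$ is left adjoint to $\ev_q$, this functor is the left Kan extension of $F$ along $l_q$. By transitivity of Kan extensions, the unit $F(W)\to H(l_qW)$ therefore induces an equivalence
\[
e\colon\colim_{W\in\cW,\ \Tot l_q(W)\to X}F(W)\xrightarrow{\ \simeq\ }\colim_{V\in\cV_n,\ \Tot V\to X}H(V).
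\]
Suppose that $q<n$. By Lemma \ref{lem:disk}, the source of $e$ is indexed by $\cW$ itself. This category has the terminal object $0$, so the colimit is $F(0)=0$. The source of $c_H$ is also zero, because $H\circ j=0$. Suppose that $q=n$. By the same lemma, precomposition with $\Tot\pi$ identifies the categories which index the sources of $c_H$ and of $e$. The composite
\[
F(W)\to H(l_nW)\xrightarrow{H(\pi)}H(jW)=F(W)
\]
is the identity, so $\pi$ identifies $c_H$ with $e$. This proves the claim.

The source and target of $c_H$ are exact in $H$, and $\Tot F(-)$ is a finite limit of the functors $F\circ\ev_q$. Hence $c_H$ is an equivalence for $H=\Tot F(-)$. For this $H$ we have $H(jW)\simeq\Sigma^{-n}F(W)$, and the composite of $c_H$ with the map to $G(X)$ is the $n$-fold desuspension of
\[
\colim_{W\in\cW,\ W\to\Sigma^nX}F(W)\longrightarrow G(\Sigma^nX).
\]
This is an equivalence by Proposition \ref{prop:conn}.
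\end{proof}

\section{\texorpdfstring{$\infty$}{Infinity}-categories of graded rings}\label{sec:graded}

The free $\Eoo$-algebra on an object of $\cV$ need not have finite length, although each of its homogeneous pieces does. We therefore keep the pieces separate.

For an $\infty$-category $\cC$, let $\Fam(\cC)$ be its free completion under small coproducts. Its objects are families $X=(X_i)_{i\in I}$ indexed by sets, and
\[
\Map\big((X_i)_{i\in I},(Y_j)_{j\in J}\big)=\prod_{i\in I}\coprod_{j\in J}\Map_\cC(X_i,Y_j).
\]
We identify $\cC$ with the full subcategory of families having one member. If $\cC$ is symmetric monoidal, then so is $\Fam(\cC)$, with $X\otimes Y=(X_i\otimes Y_j)_{(i,j)\in I\times J}$. Symmetric monoidal and lax symmetric monoidal functors extend to families termwise. For families of spectra or of cosimplicial spectra, the sum $X^\oplus=\bigoplus_iX_i$ is a symmetric monoidal functor.

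\begin{defn}
A \emph{graded $\Eoo$-ring} is an object $R$ of $\CAlg(\Fam(\Sp))$. Its index set $I$ is a commutative monoid, its multiplication consists of maps $R_i\otimes R_j\to R_{i+j}$, and $R^\oplus$ is an $\Eoo$-ring. We call $R$ \emph{bounded} if each $R_i$ is bounded.
\end{defn}

The bounds may depend on $i$. Ordinary $\Eoo$-rings are the graded rings with $I=\{0\}$.

\begin{lem}\label{lem:free}
The forgetful functors $\CAlg(\Fam(\cV))\to\Fam(\cV)$ and $\CAlg(\Fam(\Sp))\to\Fam(\Sp)$ have left adjoints $\Sym$. The canonical map $\Sym(\Tot V)\to\Tot\Sym(V)$ is an equivalence for every $V\in\Fam(\cV)$.
\end{lem}

\begin{proof}
Let $\cC$ be $\cD$ or $\Sp$, and let $G$ be a finite group. Then $\cC$ has colimits indexed by $BG$, and they are preserved by the tensor product in each variable. The same is true of $\Fam(\cC)$. Indeed, if $G$ acts on $(X_i)_{i\in I}$, the formula for mapping spaces shows that the colimit is the family $((X_i)_{hG_i})$ indexed by $I/G$, where $G_i$ is the stabilizer of a representative $i$. Coproducts in $\Fam(\cC)$ are also preserved by the tensor product. So free commutative algebras exist and are given by $\coprod_n(X^{\otimes n})_{h\Sigma_n}$ \cite[Section 3.1.3]{HA}. Explicitly, $\Sym(X)$ is indexed by the finitely supported functions $n\colon I\to\N$, and its members are
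\[
\bigotimes_{i\in I}\Sym^{n(i)}(X_i).
\]
By Lemma \ref{lem:length}, this construction preserves the full subcategory $\Fam(\cV)\subseteq\Fam(\cD)$ and commutes with termwise totalization.
\end{proof}

For a graded $\Eoo$-ring $R$, let $\cI_R$ be the $\infty$-category of pairs consisting of an algebra $P\in\CAlg(\Fam(\cV))$ and a map of graded $\Eoo$-rings $\Tot P\to R$. The next proposition says that colimits over $\cI_R$ can be computed without reference to the multiplication.

\begin{prop}\label{prop:cofinal}
Let $R=(R_i)_{i\in I}$ be a graded $\Eoo$-ring. Then $\cI_R$ is sifted. For every functor $H\colon\cV\to\Sp$ there is a natural equivalence
\[
\colim_{P\in\cI_R}\ \bigoplus_kH(P_k)\ \simeq\ \bigoplus_{i\in I}\ \colim_{V\in\cV,\ \Tot V\to R_i}H(V),
\]
where $k$ runs over the index set of $P$.
\end{prop}

\begin{proof}
Finite coproducts of commutative algebras are tensor products, and $\Tot$ preserves them. So $\cI_R$ has finite coproducts and is sifted.

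Let $\cJ_R$ be the $\infty$-category of pairs consisting of $V\in\Fam(\cV)$ and a map of families $\Tot V\to R$. By Lemma \ref{lem:free}, the forgetful functor $\cI_R\to\cJ_R$ has a left adjoint. It takes $V$ to $\Sym(V)$, equipped with the map $\Tot\Sym(V)\simeq\Sym(\Tot V)\to R$. A right adjoint is cofinal \cite[Theorem 4.1.3.1]{HTT}, so we may take the colimit on the left over $\cJ_R$.

The colimit over $\cJ_R$ is the value at $R$ of the left Kan extension of $V\mapsto\bigoplus_kH(V_k)$ along $\Tot\colon\Fam(\cV)\to\Fam(\Sp)$. The functor $V\mapsto\bigoplus_kH(V_k)$ is itself the left Kan extension of $H$ along $\cV\subseteq\Fam(\cV)$. By transitivity, we obtain the colimit of $H$ over the pairs consisting of $V\in\cV$ and a map of families $\Tot V\to R$. Such a map is a choice of $i\in I$ and a map $\Tot V\to R_i$, which gives the right hand side.
\end{proof}

Combining this with Proposition \ref{prop:key}, we obtain the statement used in the next two sections.

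\begin{cor}\label{cor:key}
For every approximation $F\to G|_\cW$ and every bounded graded $\Eoo$-ring $R$, the natural map
\[
\colim_{P\in\cI_R}\ \bigoplus_k\Tot F(P_k)\longrightarrow\bigoplus_{i\in I}G(R_i)
\]
is an equivalence. In particular, the source vanishes if $F$ is additive and vanishes on free spectra. \qed
\end{cor}

\section{Derived rings from ring spectra}\label{sec:main}

Let $P\in\CAlg(\Fam(\cV))$. Then $P^\oplus$ is a cosimplicial connective $\Eoo$-ring, and $\pi_0(P^\oplus)$ is a cosimplicial commutative ring. Its limit in $\DAlg$ is a derived ring
\[
A(P)=\Tot\pi_0(P^\oplus).
\]
We define $\Theta\colon\CAlg(\Fam(\Sp))\to\DAlg$ as the left Kan extension of $A$ along $\Tot$, so that
\[
\Theta(R)=\colim_{P\in\cI_R}A(P).
\]

\begin{thm}\label{thm:main}
For bounded graded $\Eoo$-rings $R$, there is a natural equivalence $\Theta(R)\simeq\Z\otimes R^\oplus$ of $\Eoo$-algebras over $\Z$. In particular, on bounded $\Eoo$-rings the functor $R\mapsto\Z\otimes R$ lifts to derived rings.
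\end{thm}

\begin{proof}
For $P\in\CAlg(\Fam(\cV))$ put $E(P)=\Z\otimes(\Tot P)^\oplus$. The maps
\[
(\Tot P)^\oplus\to P^\oplus\to\pi_0(P^\oplus)
\]
of cosimplicial $\Eoo$-rings, with constant source, induce a natural map $E(P)\to A(P)$ in $\CAlg_\Z$. Passing to colimits, we obtain natural maps
\[
\Z\otimes R^\oplus\xleftarrow{\ a\ }\colim_{P\in\cI_R}E(P)\xrightarrow{\ b\ }\Theta(R)
\]
of $\Eoo$-algebras over $\Z$. As $\cI_R$ is sifted, both colimits are computed in spectra.

The underlying spectrum of $E(P)$ is $\bigoplus_k\Tot(\Z\otimes P_k)$. So $a$ is an equivalence by Corollary \ref{cor:key}, applied to $G=\Z\otimes-$ and $F=G|_\cW$.

The totalization of a cosimplicial abelian group is its associated cochain complex, and this commutes with sums. So the underlying spectrum of $A(P)$ is $\bigoplus_k\Tot\pi_0(P_k)$, and $E(P)\to A(P)$ is induced by the truncation $\Z\otimes W\to\pi_0W$. The fiber of this truncation is an additive functor of $W\in\cW$ which vanishes on free spectra. By Corollary \ref{cor:key}, the fiber of $b$ is zero.
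\end{proof}

\begin{eg}
Functoriality identifies $\Theta$ with the known structures in the known cases.
\begin{enumerate}
\item If $\Z\otimes R^\oplus$ is discrete, then $\Theta(R)$ is this ordinary ring.
\item Let $X$ be a finite complex. The limit cone defining $\bS^X$ gives a map of derived rings $\Theta(\bS^X)\to\lim_X\Z$. It is an equivalence, because it is one on underlying spectra.
\item Let $M$ be an $\Eoo$-monoid with finite dimensional components. Then $\Sigma^\infty_+M$ is a bounded ring graded by $\pi_0M$. By Theorem \ref{thm:null}, $M$ is the realization of a simplicial commutative monoid $M_\bullet$. Grade each $\Sigma^\infty_+M_q$ by $\pi_0M$. The map $|\Theta(\Sigma^\infty_+M_\bullet)|\to\Theta(\Sigma^\infty_+M)$ is an equivalence on underlying spectra, so $\Theta(\Sigma^\infty_+M)$ is the simplicial monoid ring $\Z[M_\bullet]$.
\end{enumerate}
\end{eg}

\section{Frobenius lifts}\label{sec:frob}

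Fix a prime $p$. Derived $\Fp$-algebras have a natural Frobenius endomorphism, which is $x\mapsto x^p$ on discrete algebras \cite{Hol}. By a \emph{$\delta$-structure} on a $p$-complete derived ring $A$ we mean an endomorphism $\psi$ of $A$ together with a homotopy, through maps of derived $\Fp$-algebras, between $\Fp\otimes_\Z\psi$ and the Frobenius. For discrete rings this is a $\delta$-structure in the usual sense \cite[Remark 2.5]{BS}. For animated and derived rings see \cite[Appendix A]{BL} and \cite{Hol}.

Write $TX=X^{tC_p}$ for the Tate construction of the trivial action. We use the following results from \cite[Theorem I.3.1, Proposition III.3.1, Theorem III.1.7]{NS}. The Tate construction is exact and lax symmetric monoidal. The canonical map $\can\colon X\to TX$ and the Tate diagonal $X\to(X^{\otimes p})^{tC_p}$ are lax symmetric monoidal transformations. If $X$ is bounded below, then the Tate diagonal is a $p$-completion.

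The next lemma is a known form of the Segal conjecture; see \cite{Sub} for more general statements.

\begin{lem}\label{lem:lin}
If $X$ is bounded, then $\can\colon X\to TX$ is a $p$-completion.
\end{lem}

\begin{proof}
By exactness and Lemma \ref{lem:dim}, we may assume $X=\bS^{(I)}$. The diagonal $I\to I^p$ gives an equivariant map $X\to X^{\otimes p}$. Its cofiber is induced from the trivial group, so the map is an equivalence on Tate constructions. The composite $X\to TX\to(X^{\otimes p})^{tC_p}$ agrees with the Tate diagonal on each summand $\bS$, and hence on $X$.
\end{proof}

We need the Tate-valued Frobenius of \cite[Section IV.1]{NS} for a graded ring $R=(R_i)_{i\in I}$. Let $TR$ be the graded ring $(TR_i)_{i\in I}$. The diagonal is a $C_p$-invariant submonoid of $I^p$, so $(R_i^{\otimes p})_{i\in I}$ is an equivariant subalgebra of $R^{\otimes p}$. The multiplication restricts to an equivariant algebra map from it to $R$, and $C_p$ acts trivially on both index sets. Apply the Tate construction termwise and precompose with the Tate diagonals. This gives a natural map of graded rings
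\[
\varphi\colon R\to TR,\qquad R_i\to(R_i^{\otimes p})^{tC_p}\to TR_{pi}.
\]
If $R$ is bounded, then by Lemma \ref{lem:lin} the map $\can^{-1}\varphi$ is defined as an $\Eoo$-endomorphism of $(\Z\otimes R^\oplus)^\wedge_p$.

\begin{thm}\label{thm:frob}
For a bounded graded $\Eoo$-ring $R$, the derived ring $\Theta(R)^\wedge_p$ has a natural $\delta$-structure. Under the equivalence of Theorem \ref{thm:main}, its Frobenius lift is $\can^{-1}\varphi$.
\end{thm}

\begin{proof}
Let $P\in\CAlg(\Fam(\cV))$, and apply $T$, $\can$ and $\varphi$ in each cosimplicial degree. For an abelian group $M$, the map $\can$ identifies $\pi_0TM$ with $M/p$. Using the truncation $P\to\pi_0P$, we obtain natural maps of cosimplicial commutative rings
\[
\can,\varphi\colon\pi_0(P^\oplus)\to\pi_0((TP)^\oplus)
\qquad\text{and}\qquad
\rho\colon\pi_0((TP)^\oplus)\to\pi_0(P^\oplus)/p.
\]
The composite $\rho\circ\can$ is reduction modulo $p$. For a homogeneous element $x$, represented by a map from $\bS$, naturality of the Tate diagonal gives $\rho\varphi(x)=x^p$. Both sides are ring homomorphisms, so the formula holds for all $x$. These are equalities of maps of ordinary rings, so they require no further coherence data.

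Now totalize, and take the colimit over $\cI_R$, in derived rings. We obtain maps
\[
\can,\varphi\colon\Theta(R)\to B
\qquad\text{and}\qquad
\rho\colon B\to\Fp\otimes_\Z\Theta(R),
\]
where $B=\colim_{P}\Tot\pi_0((TP)^\oplus)$. To identify the target of $\rho$ we have used that $\pi_0W$ is torsion free for $W\in\cW$. The composite $\rho\circ\can$ is the reduction map. By naturality of the Frobenius, $\rho\circ\varphi$ is the reduction map followed by the Frobenius.

For $W=\bS^{(I)}$, Lemma \ref{lem:lin} identifies $\pi_0W\to\pi_0TW$ with the $p$-completion of $\Z^{(I)}$. So the additive functor
\[
W\mapsto\Fp\otimes_\Z\operatorname{fib}(\pi_0W\to\pi_0TW)
\]
vanishes on free spectra. By Corollary \ref{cor:key}, the map $\can\colon\Theta(R)\to B$ is an equivalence modulo $p$, and its inverse modulo $p$ is induced by $\rho$. Hence $\psi=\can^{-1}\varphi$ is an endomorphism of the derived ring $\Theta(R)^\wedge_p$, and its reduction modulo $p$ is naturally identified with the Frobenius.

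It remains to compare $\psi$ with the Frobenius of $R$. The terms of $P$ are connective, so $\can$ and $\varphi$ factor through $\tau_{\ge0}TP$. With either of them as the vertical maps, we have a commutative diagram of $\Eoo$-algebras
\[
\xymatrix{
\Z\otimes R^\oplus\ar[d]&\colim_P\Z\otimes(\Tot P)^\oplus\ar[l]_-a\ar[r]^-b\ar[d]&\Theta(R)\ar[d]\\
\Z\otimes(TR)^\oplus&\colim_P\Z\otimes(\Tot\tau_{\ge0}TP)^\oplus\ar[l]\ar[r]&B.
}
\]
The top maps are the equivalences of Theorem \ref{thm:main}. All three vertical maps $\can$ are equivalences modulo $p$. For the left one this is Lemma \ref{lem:lin}, for the middle one it follows from that lemma and Corollary \ref{cor:key}, and the right one was treated above. So every horizontal map is an equivalence after $p$-completion. The two rows therefore identify $\psi$ with the endomorphism $\can^{-1}\varphi$ of $(\Z\otimes R^\oplus)^\wedge_p$.
\end{proof}

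\section{Connective rings and spectral schemes}\label{sec:app}

We conclude with the connective case, where boundedness is the same as finite Tor-amplitude over $\bS$.

\begin{cor}\label{cor:conn}
Let $R$ be a connective $\Eoo$-ring of finite Tor-amplitude over $\bS$.
\begin{enumerate}
\item The algebra $\Z\otimes R$ is naturally an animated ring, and $(\Z\otimes R)^\wedge_p$ is naturally an animated $\delta$-ring. In particular, $\pi_0(R^\wedge_p)$ is a $\delta$-ring.
\item The ring $H_*(R;\Z)$ has natural divided powers on its elements of positive even degree. In particular, $n!$ divides $x^n$ for every such $x$.
\item The spectrum of units $\mathrm{gl}_1(\Z\otimes R)$ is naturally a $\Z$-module.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from Theorems \ref{thm:main} and \ref{thm:frob}, since connective derived rings are animated and $R^\wedge_p\to(\Z\otimes R)^\wedge_p$ is an isomorphism on $\pi_0$. Part (ii) holds for the homotopy ring of any simplicial commutative ring, by a theorem of Cartan \cite{Cartan}. For (iii), the units of an animated ring form a grouplike animated commutative monoid, which is a connective $\Z$-module.
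\end{proof}

\begin{cor}
Let $X$ be a spectral scheme which is locally of finite Tor-amplitude over $\bS$. Then the base change of $X$ to $\Z$ underlies a derived scheme.
\end{cor}

\begin{proof}
The base change has the same underlying space as $X$, since $\pi_0(\Z\otimes R)=\pi_0R$ for connective $R$. For an affine open $U$, the ring $\mathcal O_X(U)$ is bounded, because it is a finite limit of localizations of bounded rings. So $U\mapsto\Theta(\mathcal O_X(U))$ is a presheaf of animated rings on the affine opens. Its underlying presheaf of $\Eoo$-algebras is the structure sheaf of the base change. The forgetful functor is conservative and preserves limits and localizations. Hence this presheaf is a sheaf, and it restricts on each $U$ to the structure sheaf of the derived affine scheme of $\Theta(\mathcal O_X(U))$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
In an animated ring the square of a class of degree $2$ is divisible by $2$. This shows that none of the hypotheses of Theorem \ref{thm:main} can be dropped.
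\begin{enumerate}
\item \emph{Boundedness.} The ring $H_*(\mathrm{MU};\Z)$ is polynomial, with a generator of degree $2$.
\item \emph{The base.} The commutative differential graded ring $\Z[x]/x^3$, with $|x|=2$ and zero differential, is an $\Eoo$-algebra over $\Z$ with perfect underlying module. It is not a derived ring. Consequently it is not of the form $\Z\otimes R$ for any bounded below $\Eoo$-ring $R$.
\item \emph{Full commutativity.} For $n<\infty$, the free $\mathbb E_n$-ring on a class $x$ of degree $2$ is graded, and its homogeneous pieces are finite spectra. But $x^2$ generates the bottom homology group $\Z$ of the piece of weight two.
\end{enumerate}
\end{rmk}

\end{document}
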